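\documentclass[10pt]{article}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\Z}{\ensuremath{\mathbf Z}}
\newcommand*{\R}{\ensuremath{\mathbf R}}
\newcommand*{\di}{\mathrm d}

\begin{document}

\title{Braid-positive links are Legendrian simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The closure of a positive braid has a well known Legendrian representative, and
K\'alm\'an conjectured in 2006 that every other one is a stabilization of it. We prove
this conjecture. In particular, braid-positive links are both Legendrian and transversely
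simple, and the Legendrian closure of a positive braid depends only on its smooth link
type. The main step applies Bennequin's inequality to an auxiliary positive braid, which
we find as a periodic orbit on a convex disk.
\end{abstract}

\section{Introduction}

Positive braids have been a generous source of Legendrian links for twenty years.
K\'alm\'an computed their contact homology and described their augmentations and rulings
\cite{K1,K2}, and later they became a testing ground for the relation between Lagrangian
fillings and cluster algebras \cite{STWZ,GSW}. All of that work is about one particular
Legendrian representative of each closed braid. The purpose of this paper is to show that
there is essentially no other.

Let $\beta$ be a positive braid with $q$ strands and $w$ crossings. Draw it horizontally
and join its right endpoints to its left endpoints by $q$ nested arcs with two cusps each.
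This is the front of the \emph{Legendrian closure} $L_\beta$, also known as the rainbow
closure. It has $tb=w-q$, and each of its components has rotation number $r=0$. The smooth
link types that arise this way are called \emph{braid-positive}. Our main result settles
Conjecture 1.1 of \cite{K2}.

\begin{theorem}\label{thm:main}
Let $\beta$ be a positive braid. If a Legendrian link $L$ in the standard contact
$3$--sphere is smoothly isotopic to $L_\beta$, then it is Legendrian isotopic to a
stabilization of $L_\beta$. The Legendrian isotopy can be chosen to match the components
in the same way as any given smooth isotopy does.
\end{theorem}

\begin{cor}\label{cor:main}
Let $K$ be an oriented braid-positive link type with labeled components.
\begin{enumerate}
\item[(a)] Legendrian representatives of $K$ are classified by the Thurston--Bennequin and
rotation numbers of their components.
\item[(b)] Transverse representatives of $K$ are classified by the self-linking numbers of
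their components.
\item[(c)] If the positive braids $\beta$ and $\beta'$ both close up to $K$, then $L_\beta$
and $L_{\beta'}$ are Legendrian isotopic.
\end{enumerate}
\end{cor}

By (c), every Legendrian isotopy invariant of $L_\beta$, for instance the contact homology
studied in \cite{K1,K2}, is an invariant of the smooth link.

Several special cases were known. They include the unknot \cite{EF}, positive torus knots
\cite{EH1}, positive torus links and some related links \cite{DG,DET}, and the knots
obtained from these by connected sums \cite{EH2} and sufficiently positive cablings
\cite{ELT,CEM}. For arbitrary positive braids, the two closest results concern
representatives with maximal invariants. Etnyre and Van Horn-Morris \cite{EVHM} proved
that the transverse representative with maximal self-linking number is unique. Etnyre and
V\'ertesi \cite{EV} studied Legendrian braids in a standard cylinder or solid torus, and
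proved in particular that an open positive braid has a unique representative with maximal
$tb$. In their setting a standard braid axis is given in advance, whereas in $S^3$ the main
difficulty is to find one. As far as I know, even part (c) of the Corollary was open.

The idea of the proof is to join the strands of $L$ by a Legendrian arc, called a crossbar,
along which the contact planes twist as little as possible. Carrying the crossbar once
around the braid sweeps out a disk. Suppose that $L$ does not destabilize and the twisting
is not zero. Then all dividing arcs that start on the crossbar run to the opposite end of
the disk, and following them again and again leads to a closed Legendrian curve. This curve
is a positive braid, too, and it violates Bennequin's inequality.

Section \ref{sec:prelim} collects the tools that we need. The argument just outlined is
carried out in section \ref{sec:bar}, whose result is Theorem \ref{thm:bar}. An untwisted
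crossbar has a neighborhood in which $L$ is a standard front, and in section
\ref{sec:front} we pull the crossings of $\beta$ into that neighborhood one at a time. The
last section contains some examples.

\section{Preliminaries}\label{sec:prelim}

We work in $S^3$ with its tight contact structure $\xi$. Links are oriented, their
components are labeled, and isotopies respect both. A \emph{stabilization} of a link is the
result of adding any number of zigzags to it, possibly none. A Legendrian link that cannot
be destabilized will be called a \emph{peak}. Corners of piecewise smooth Legendrian curves
are rounded without mention.

A braid is a motion of points in the $yz$--plane, with $x$ as time. We draw the $y$--axis
horizontally and the $z$--axis vertically, so that a positive crossing is a
counterclockwise exchange of two points. If a Legendrian link is smoothly the closure of a
positive braid with $q$ strands and $w$ crossings, then Bennequin's inequality \cite{Be}
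gives
\begin{equation}\label{eq:ben}
tb\le w-q.
\end{equation}
Hence $L_\beta$ is a peak, and any link of the same smooth type is a stabilization of some
peak. What we have to prove is that the peak is unique.

Let $a$ be a Legendrian arc with a framing that is transverse to $\xi$ at the endpoints. We
write $\omega(a)$ for the number of left-handed half twists that $\xi$ makes along $a$
relative to the framing. This is a signed count of the points where the framing lies in
$\xi$. Arcs on a surface $F$ are framed by a line field transverse to $F$, and then we write
$\omega_F$. For a Legendrian knot whose framing has framing number $n$, we have
\begin{equation}\label{eq:tb}
tb=n-\omega/2.
\end{equation}

\subsection{Convex disks}

We use convex surfaces \cite{Gi} through the following standard fact (see \cite{Kan} and
\cite[Proposition 3.1]{Ho}, and \cite[section 2.2]{LO} for the formulation with graphs).
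Let $F$ be an embedded disk and $G\subset F$ a Legendrian graph containing $\partial F$.
Suppose that $\xi$ is tangent to $F$ at the vertices of $G$ and that $\omega_F(e)\ge0$ for
each edge $e$. Then $F$ can be made convex by a $C^0$--small isotopy that fixes $G$ and the
tangent planes at its vertices. The dividing set $\Gamma$ meets each edge $e$ in exactly
$\omega_F(e)$ points, and since $\xi$ is tight, $\Gamma$ consists of arcs.

We call the components of $F\setminus\Gamma$ \emph{regions}, and the components of
$\partial F\setminus\Gamma$ \emph{intervals}. The next statement is a form of the Legendrian
realization principle \cite{Kan,Ho}.

\begin{lemma}\label{lem:real}
Let $F$ be a convex disk as above. Suppose that we are given properly embedded arcs in
distinct regions, each of which joins two different intervals. Then we can isotope the arcs
in their regions, fixing them near their endpoints, and isotope $F$ relative to $\partial F$
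in an arbitrarily thin invariant neighborhood, so that the arcs become Legendrian with
$\omega_F=0$.
\end{lemma}

\begin{proof}
Let $F\times(-\epsilon,\epsilon)$ be an invariant neighborhood. Multiply the Hamiltonian of
its contact vector field by a cut-off function of the second coordinate. The new vector
field differs from a multiple of the old one by a field that is tangent to the
characteristic foliation. As $\partial F$ is Legendrian, its flow identifies the
neighborhood with $F\times\R$, where $\xi$ is invariant in the coordinate $u$ of $\R$.

Over a region, $\xi=\ker(\di u+\lambda)$, where $\di\lambda$ is an area form that has
infinite area near every point of $\Gamma$. If the arc $c$ joins different intervals, then
the region has a dividing arc in its boundary on each side of $c$. Pushing a finger of $c$
toward one of them, we can achieve $\int_c\lambda=0$. The Legendrian lift $u=-\int\lambda$
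of $c$ then lies on the graph of a function that vanishes on $\partial F$. Along the lift,
$\partial_u$ is transverse both to this graph and to $\xi$, so $\omega_F=0$.
\end{proof}

Our disks will have other Legendrian arcs attached to them. These will always leave $F$ at a
vertex, in a direction that is tangent to $F$ and points out of it. Therefore a thin
neighborhood $F\times(-\epsilon,\epsilon)$ misses them, and they are not affected by the
isotopies above.

\begin{lemma}\label{lem:replace}
Let $L$ be a peak. Let $L'$ be obtained from it by replacing an arc $a$ with a Legendrian
arc $a'$, so that $a\cup a'$ bounds an embedded disk that meets $L$ only in $a$. Then
$tb(L')\le tb(L)$, and in case of equality $L'$ is Legendrian isotopic to $L$.
\end{lemma}

\begin{proof}
A regular neighborhood of the disk is a ball that meets both links in an unknotted arc, and
outside of which they agree. Make its boundary a standard convex separating sphere in the
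sense of \cite{EH2}. As explained there, this sphere splits the links as Legendrian
connected sums $L=L''\#U$ and $L'=L''\#U'$, with the same $L''$. (The components that miss
the ball play no role.) Here $U$ and $U'$ are unknots, so by \cite{EF} they are
stabilizations of the unknot with $tb=-1$. That unknot is the unit for connected sums, hence
$L$ and $L'$ are both stabilizations of $L''$. Since $L$ is a peak, it is Legendrian
isotopic to $L''$.
\end{proof}

\begin{cor}\label{cor:bigon}
Suppose that a peak $L$ meets a convex disk $F$ in some edges of $\partial F$, and that
$\Gamma$ meets $\partial F\setminus L$. Then no dividing arc has both of its endpoints on
the same one of those edges.
\end{cor}

\begin{proof}
Otherwise, take a parallel copy of the dividing arc just outside the half-disk that it cuts
off. It joins different intervals because $\Gamma$ meets $\partial F\setminus L$. Lemma
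\ref{lem:real} makes it Legendrian with $\omega_F=0$, while the arc of $L$ with the same
endpoints has $\omega_F\ge2$. Replacing the latter with the former raises $tb$, contrary to
Lemma \ref{lem:replace}.
\end{proof}

\subsection{Positive isotopies}

It is well known in dynamics that the periodic orbits of the Lorenz template, and those of
compositions of twist maps, are positive braids \cite{BW,GVV}. We need the following version
of that observation.

\begin{Def}
An isotopy of the $yz$--plane is \emph{positive} if it is a finite concatenation of
isotopies of two kinds: those that take vertical lines to vertical lines, and the shears
$(y,z)\mapsto(y-sz,z)$ with $s$ increasing.
\end{Def}

In the next lemma, braids are read from the order of the $y$--coordinates, which are assumed
to be distinct at the beginning and at the end.

\begin{lemma}\label{lem:pos}
\begin{enumerate}
\item[(a)] During a positive isotopy, tangent vectors pass the vertical direction only
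counterclockwise, and every finite set traces a positive braid.
\item[(b)] Any positive braid between two given $q$--point sets is traced by a positive
isotopy that preserves the horizontal direction at each of the $q$ moving points.
\end{enumerate}
\end{lemma}

\begin{proof}
Isotopies of the first kind preserve the vertical direction and the order of
$y$--coordinates. A shear turns a vertical vector counterclockwise, whether it is a tangent
vector or the vector between two points. This proves (a).

For (b), the maps $(y,z)\mapsto(a(y),z+b(y))$, where $a$ is increasing and $b$ is constant
near each of the points, move the points to any position with the same order of
$y$--coordinates. To produce $\sigma_i$, put the points at $(1,0),\ldots,(q,0)$, raise the
$(i+1)$st to height $1$, and shear until $s=3/2$.
\end{proof}

\section{Crossbars}\label{sec:bar}

Throughout this section, $\beta$ is a positive braid on $q\ge2$ strands and $L$ is a
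Legendrian link of the smooth type of its closure.

Embed $V=S^1\times\R^2$ in $S^3$ as an unknotted open solid torus, so that the circles
$(y,z)=\text{const.}$ are unlinked. The planes $x=\text{const.}$ are called \emph{pages}.
Let $K_\beta\subset V$ be a closed braid that meets the page $x=0$ in $q$ points of the
$y$--axis, and traces $\beta$ as $x$ goes around. Let $\ell_\beta$ be the segment from the
first of these points to the last. We frame the graph $K_\beta\cup\ell_\beta$ by
$\partial_z$. On a closed braid in $V$, this is the blackboard framing.

\begin{Def}\label{def:bar}
A \emph{crossbar} of $L$ is a Legendrian arc $\ell$, together with a framing of the graph
$L\cup\ell$, such that
\begin{itemize}
\item an ambient isotopy takes $L\cup\ell$ to $K_\beta\cup\ell_\beta$ as a framed graph, and
\item each of the $q$ edges of $L$ and the $q-1$ edges of $\ell$ has $\omega\ge0$.
\end{itemize}
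The \emph{length} of the crossbar is $T=\omega(\ell)$.
\end{Def}

At a vertex, $\xi$ is spanned by the directions of $L$ and $\ell$. So the framing is
transverse to $\xi$ there, and $\omega$ makes sense for each edge.

\begin{lemma}
Crossbars exist.
\end{lemma}

\begin{proof}
Start with a smooth arc and a framing that satisfy the first condition. Rotating a
neighborhood of each vertex around $L$, we make the arc tangent to $\xi$ there. An extra
half turn at a vertex transfers one unit of $\omega$ between the two adjacent edges of $L$,
in whichever direction we like. Each component of $L$ is the closure of a positive braid, so
by \eqref{eq:ben} and \eqref{eq:tb} its total $\omega$ is positive. Thus we can arrange
$\omega\ge0$ on all edges of $L$. Now make the arc Legendrian near the vertices, approximate
the rest of it by a Legendrian arc, and add zigzags until its edges have $\omega\ge0$, too.
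\end{proof}

\begin{theorem}\label{thm:bar}
If $L$ is a peak, then it has a crossbar of length $0$.
\end{theorem}

The proof takes up the rest of the section.

\subsection{The box}

Let $\ell$ be a crossbar of length $T$. Let $m_j$ be the value of $\omega$ on the part of
$\ell$ between its first and $j$th vertex, so that $0=m_1\le\cdots\le m_q=T$. Our model for
a neighborhood of $\ell$ is the \emph{box}
\[Q=\{\,|x|\le R,\ -\tfrac\pi2\le y\le T\pi+\tfrac\pi2,\ |z|\le R\,\},\qquad
\xi=\ker(\cos y\,\di z-\sin y\,\di x).\]
The set $|y-m\pi|<\pi/2$ is the $m$th \emph{band}, where $m=0,\ldots,T$. Note that
$\partial_z$ is transverse to $\xi$ in each band, and that $\xi$ makes a left-handed half
twist as we cross a band in the $y$--direction. Any function $z=f(x)$ is the \emph{front} of
a Legendrian arc in the $m$th band, given by $y=m\pi+\arctan f'(x)$.

Fix an odd non-decreasing function $g$ with $g(x)=x$ near $0$ and $g(x)=1$ for $x\ge2$.

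\begin{lemma}\label{lem:box}
Let $R>q$ be arbitrary. After a Legendrian isotopy of $L$ that keeps $\ell$ a crossbar, some
neighborhood of $\ell$ is contactomorphic to $Q$ in such a way that $\ell$ lies on the
$y$--axis, its framing is $\partial_z$ up to homotopy, and the $j$th strand of $L\cap Q$ is
the arc in the band $m_j$ with front $z=jg(x)$, oriented by increasing $x$.
\end{lemma}

\begin{proof}
Extend $\ell$ slightly and identify it with the $y$--axis of $Q$, placing the $j$th vertex
at $y=m_j\pi+\arctan j$. By the Legendrian neighborhood theorem, this extends to a
contactomorphism of neighborhoods. The framing of $\ell$ is homotopic to $\pm\partial_z$
because the two have the same $\omega$ on each edge. Using the symmetry
$(x,z)\mapsto(-x,-z)$ we make the sign positive, and then all strands are oriented by
increasing $x$. The front of the $j$th strand passes through the origin with slope $j$.

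The dilations of the $xz$--plane preserve $\xi$. After a large one, the neighborhood
contains $Q$ and the fronts are $C^1$--close to the lines $z=jx$ for $|x|\le 2R$. Deform them
linearly to $z=jg(x)$ for $|x|\le R$, using a common cut-off function beyond that. Their
order is preserved on each side of $x=0$, as are their values and slopes at $x=0$. So this
is a Legendrian isotopy of the required kind.
\end{proof}

Let $\Pi=(-\frac\pi2,T\pi+\frac\pi2)\times\R$, which we identify with the $yz$--plane by
reparametrizing $y$. By Definition \ref{def:bar} and the uniqueness of tubular
neighborhoods, the coordinates of the interior of $Q$ extend to smooth coordinates on
$V=(\R/4R\Z)\times\Pi$ in which $L\cup\ell$ is $K_\beta\cup\ell_\beta$. Of course, we know
nothing about $\xi$ outside of $Q$.

\subsection{The wall}

For $2\le x\le R$, the strands of $L$ stand still at the points $P_j=(m_j\pi,j)$. We
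describe their motion from $x=R$ to $x=4R$ by an isotopy $\varphi$ of $\Pi$ that has three
stages. The first stage will be specified in a moment. The second is $C^1$--small, and
translates a neighborhood of each $P_j$ to the right by $j\eta$, for a small $\eta>0$. After
this the $y$--coordinates of the points are strictly increasing, as they were at $x=0$. The
third stage is a positive isotopy from Lemma \ref{lem:pos}(b) that takes the points along
$\beta$ to the vertices of $\ell$.

Let $c\subset\Pi$ be the arc that $\varphi$ takes to $\ell$. It passes through the $P_j$ with
horizontal tangents. Perturbing the second stage, we make $c$ transverse to the lines
$y=m\pi$. The intersections of $c$ with these lines are called \emph{nodes}, and the $P_j$
are among them. Finally, we choose the first stage so that $c$ is a horizontal segment near
each node. This can be done by moving points vertically, fixing the nodes and the horizontal
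direction at the $P_j$.

\begin{lemma}\label{lem:nodes}
Any set of nodes that lie in distinct bands traces a positive braid under $\varphi$. The
tangent line of $c$ at any node turns by an angle of at least $-\pi$, and at $P_j$ it turns
by $0$.
\end{lemma}

\begin{proof}
Nodes in distinct bands do not cross each other during the first two stages, so the first
claim follows from Lemma \ref{lem:pos}(a). The tangent at a node starts with angle $0$. Its
angle is in $(-\frac\pi2,\frac\pi2)$ after the first stage and in $(-\pi,\pi)$ after the
second. By Lemma \ref{lem:pos}(a), it then stays above $-\frac{3\pi}2$. At the end it is a
multiple of $\pi$ because $\ell$ is horizontal. At $P_j$ the tangent is horizontal all the
time.
\end{proof}

Since $\di z$ vanishes on $c$ near the nodes, the formula $x=x_0+\int\cot y\,\di z$ defines a
Legendrian lift $\hat c$ of $c$. The arc $c$ does not depend on $R$. So we may choose $x_0$,
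and then $R$, so large that $\hat c$ lies in the part $2<x<R$ of $Q$. The lifts of nodes will
also be called nodes.

The braid traced by the $P_j$ under $\varphi$ is isotopic to the part of $L$ over
$R\le x\le4R$. Hence we can deform $\varphi$, keeping its initial and final maps, into an
isotopy $\psi_x$ ($R\le x\le4R$) under which the $P_j$ follow $L$ exactly. Such a deformation
changes neither the braid traced by a finite set nor the total turning of a tangent line, so
Lemma \ref{lem:nodes} applies to $\psi$ as well.

\begin{Def}
The \emph{wall} $W$ is the embedded disk that consists of the cylinder over $c$ between
$\hat c$ and $x=R$, followed by the arcs $\{x\}\times\psi_x(c)$ for $R\le x\le4R$. Its
\emph{bottom} is $\hat c$ and its \emph{top} is $\ell$. It contains $q$ \emph{strands} of $L$
that run from the bottom to the top. Two of these are its sides, and the others cut it into
$q-1$ \emph{panels}.
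\end{Def}

The top and the bottom are separated by a gap in $Q$, across which we need some Legendrian
arcs. Assume from now on that $T>0$. In the $m$th band, choose a point $v_m\in\ell$ where
$\xi$ is tangent to $W$. For $v_0$ and $v_T$ we take the endpoints of $\ell$. In the other
bands such points exist because $\xi$ makes a half turn there, starting and ending tangent
to the page, while $W$ is transverse to the page.

For each node $p\in\hat c$ in the $m$th band, choose a Legendrian arc in that band from $v_m$
to $p$, whose front is a graph that is horizontal for $x\ge2$. We call it the \emph{bridge}
of $p$. Bridges meet $W$ only at their endpoints and have $\omega=0$ relative to
$\partial_z$. It will not matter whether they meet $L$.

Now consider the Legendrian graph formed by the top, the bottom, and the strands, with the
$v_m$ and the nodes included among its vertices. Its edges have $\omega_W\ge0$ for the
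following reasons.
\begin{itemize}
\item Along the top, $\partial_z$ is transverse to $W$, so $\omega_W$ counts the passages
from one band to the next.
\item Along a strand, the framing by $W$ is homotopic to $\partial_z$ by Lemma
\ref{lem:nodes}, and the part of $L$ in the gap has $\omega=0$. So $\omega_W$ is equal to
$\omega$ of the corresponding edge of $L$.
\item Along the bottom, $\xi$ is tangent to $W$ exactly where it contains $\partial_x$, that
is, at the nodes. There $\hat c$ is parallel to the $y$--axis and $\xi$ twists in the
left-handed sense. So $\omega_W=1$ between any two consecutive nodes.
\end{itemize}
Therefore we can make $W$ convex. Its dividing set $\Gamma$ meets the top once between
$v_{m-1}$ and $v_m$ for each $m=1,\ldots,T$, and it meets the bottom once between any two
consecutive nodes. In particular, $\Gamma$ meets the bottom of every panel.

\begin{lemma}\label{lem:through}
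If $L$ is a peak and $\ell$ has minimal length, then every dividing arc of $W$ that starts on
the top ends on the bottom.
\end{lemma}

\begin{proof}
Suppose that the dividing arc $\delta$ starts on the top and ends on the top or on a side. By
Corollary \ref{cor:bigon}, no dividing arc of a panel has both endpoints on the same strand.
Hence $\delta$ meets each strand at most once.

Let $\delta'$ be a close parallel copy of $\delta$, on the side of $\delta$ where the bottom
is. In each panel that it visits, $\delta'$ joins two different intervals, because $\Gamma$
meets the bottom of the panel. Apply Lemma \ref{lem:real} to these panels, using one
invariant neighborhood of $W$ for all of them. This makes $\delta'$ Legendrian without moving
$L$ or $\ell$.

Replace the part of $\ell$ that $\delta'$ cuts off with $\delta'$. The new Legendrian arc
$\ell'$ meets each strand exactly once. Sliding along the wall is an isotopy from
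$L\cup\ell$ to $L\cup\ell'$, and it carries the framing to one that is transverse to the
wall. Each edge of $L\cup\ell'$ consists of Legendrian arcs on the convex wall, on which
$\omega$ counts points of $\Gamma$, and possibly of an arc in the gap, on which $\omega=0$.
So $\ell'$ is a crossbar. But $\delta'$ misses $\Gamma$, while the part of $\ell$ that we
removed contains an endpoint of $\delta$. Thus $\ell'$ is shorter than $\ell$, which is a
contradiction.
\end{proof}

\subsection{A periodic orbit}

\begin{proof}[Proof of Theorem \ref{thm:bar}]
Take a crossbar of minimal length $T$ and suppose that $T>0$. By Lemma \ref{lem:through}, the
points $v_0,\ldots,v_T$ lie in distinct regions of $W$, and each of these regions reaches the
bottom. So the region of $v_m$ contains a node $p_m$. Let $f(m)$ be the number of the band in
which $p_m$ lies. Being a map of the finite set $\{\,0,\ldots,T\,\}$ to itself, $f$ has a
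periodic orbit $S$. Let $N\ge1$ be its size.

For each $m\in S$, join $p_m$ to $v_m$ by an arc in their region. By Lemma \ref{lem:real},
applied to the whole disk $W$, we can make these arcs Legendrian with $\omega_W=0$. The only
exception is when $p_m$ and $v_m$ lie in the same interval. But then they are the endpoints
of a side of $W$ that misses $\Gamma$, and we use that side. The bridge of $p_m$ leads from
$v_{f(m)}$ to $p_m$, and the $N$ bridges for $m\in S$ lie in distinct bands. Therefore the
arcs and the bridges together form a Legendrian knot $\gamma$. If we frame the arcs by $W$
and the bridges by $\partial_z$, then $\omega(\gamma)=0$.

Let us identify $\gamma$ as a smooth framed knot. For this purpose we may undo the small
isotopies of $W$. Disjoint arcs from the bottom to the top of a disk are determined up to
isotopy by their endpoints. So we may assume that our arcs follow the points $p_m$ under
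$\psi$, and at the very end slide along $\ell$, without changing their order, to the points
$v_m$. Then $\gamma$ is a closed braid in $V$ with $N$ strands. The slides and the bridges
create no crossings, so by Lemma \ref{lem:nodes} this braid is positive. Let it have $n$
crossings.

The framing of $\gamma$ by $\partial_z$ has framing number $n$. On each of the $N$ strands,
our framing differs from it by the turning of the tangent line of $c$ at $p_m$. By Lemma
\ref{lem:nodes}, this is at least $-\pi$. Thus \eqref{eq:tb} gives
\[tb(\gamma)\ge n-\frac N2>n-N,\]
which contradicts \eqref{eq:ben}.
\end{proof}

\section{Fronts}\label{sec:front}

When $T=0$, the box has a single band. Using $\tan y$ as the new coordinate $y$, the contact
structure on it becomes $\ker(\di z-y\,\di x)$, and $y$ ranges over all of $\R$. From now on
we read braids from the order of the $z$--coordinates, as is usual for fronts. A front that
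is a union of graphs represents a positive braid. We write $\Delta$ for the positive half
twist.

\begin{Def}
Let $a$ and $b$ be positive braids. A Legendrian link $L$ is in \emph{position $(a,b)$} if it
is a closed braid in an unknotted open solid torus $V=S^1\times\R^2$ with the following
properties.
\begin{itemize}
\item Any two of the circles $(y,z)=\text{const.}$ have linking number $-1$.
\item On a box $Q=I\times\R\times[-R,R]$, where $I\subset S^1$ is an interval, we have
$\xi=\ker(\di z-y\,\di x)$.
\item The part of $L$ over $I$ lies in $Q$. Its front is a union of graphs that are
horizontal near the ends of $I$, and it represents $a$.
\item The rest of $L$ represents $b$.
\end{itemize}
\end{Def}

\begin{lemma}\label{lem:start}
If $L$ has a crossbar of length $0$, then it is Legendrian isotopic to a link in position
$(\Delta,\beta\Delta)$.
\end{lemma}

\begin{proof}
The fronts $z=jg(x)$ of Lemma \ref{lem:box} represent $\Delta$. Between $x=0$ and $x=R$, the
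row of $q$ points makes a quarter turn from the $y$--axis to the $z$--axis. So the whole
closed braid, read from $x=R$ on, is $\beta$, and its part outside of the box is
$\beta\Delta^{-1}$. Change the coordinates of $V$ by a full twist, supported outside of the
box, so that this part becomes $\beta\Delta$. The new circles $(y,z)=\text{const.}$ form a
negative full twist in the old coordinates, hence their linking number is $-1$.
\end{proof}

\subsection{Moving a crossing into the box}

\begin{prop}\label{prop:peel}
Let $a$ and $b$ be positive braids. A peak in position $(a,\sigma_ib)$ is Legendrian isotopic
to a link in position $(a\sigma_i,b)$.
\end{prop}

\begin{proof}
We will use a disk that is similar to a panel. Near the right end of $Q$, the $i$th and
$(i+1)$st strands stand at two neighboring points of the $z$--axis. Let $c_0$ be an arc from
the lower point to the upper one through the half-plane $y>0$, which is horizontal near its
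endpoints and along which $z$ does not decrease. We will move this arc around $V$ and follow
the angle $\theta$ of its tangent vectors continuously. Initially $\theta=0$ at the lower
endpoint and $\theta=\pi$ at the upper one.

First straighten $c_0$ to a vertical segment, so that $\theta=\frac\pi2$. Then perform
$\sigma_i$ by giving this segment a half turn, so that $\theta=\frac{3\pi}2$. Next, perform
$b$ as in Lemma \ref{lem:pos}(b), with the plane rotated by a right angle. During this
isotopy tangent vectors pass the horizontal direction only counterclockwise. So afterwards
$\theta>\pi$ on the whole arc, and $\theta=\frac{3\pi}2$ at its endpoints. Perturb the arc to
be transverse to the $z$--axis, decreasing $\theta$ slightly at the endpoints. Finally, make
it horizontal near its intersections with the $z$--axis, which we again call nodes, without
letting the tangents there become vertical. For the resulting arc $c_1$, we have
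\[\theta\ge\pi\text{ at each node},\qquad\theta=\pi\text{ at both endpoints}.\]

Lift $c_0$ and $c_1$ to Legendrian arcs by $x=\text{const.}+\int\di z/y$. We may assume that
$|z|<R$ on $c_1$, and by stretching both arcs in the $y$--direction, we make $x$ vary as
little as we like on the lifts. So we can place $\hat c_0$ near the right end of $Q$ and
$\hat c_1$ near its left end. Just like in the construction of the wall, our motion of arcs
yields a disk $F$ that is bounded by $\hat c_0$, $\hat c_1$, and two strands, and is otherwise
disjoint from $L$. Let $Q'=I'\times\R\times[-R,R]$ be a slightly shorter box between
$\hat c_1$ and $\hat c_0$, so that it misses $F$ and the strands are horizontal near its ends.

Suppose that $e$ is a Legendrian arc on $F$ from an endpoint of $\hat c_0$, with angle
$\theta_0$, to a node of $\hat c_1$, with angle $\theta_1$. Close it up by an arc in $Q$ whose
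front is a graph that is horizontal outside of $I'$. The result is isotopic to a closed braid
with one strand. So it is an unknot, and by \eqref{eq:tb} it has
$tb=-1+(\theta_1-\theta_0)/2\pi-\omega_F(e)/2$. Since $tb\le-1$, we get
\begin{equation}\label{eq:arc}
\omega_F(e)\ge(\theta_1-\theta_0)/\pi.
\end{equation}
In particular, $\omega_F\ge1$ on the side of $F$ that starts at the lower point, and
$\omega_F\ge0$ on the other side. As before, $\omega_F=1$ on $\hat c_0$ and between
consecutive nodes of $\hat c_1$. So we can make $F$ convex, and $\Gamma$ meets $\hat c_1$.

Let $\delta$ be the dividing arc that starts on $\hat c_0$. If it ended on $\hat c_1$, then
Lemma \ref{lem:real} would give an arc $e$ with $\omega_F(e)=0$ from the lower endpoint of
$\hat c_0$ to a node of $\hat c_1$, contrary to \eqref{eq:arc}. So $\delta$ ends on a side of
$F$. Call the strand of $L$ on that side $A$, and the other one $B$. By Corollary
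\ref{cor:bigon}, $\delta$ ends at the first point of $\Gamma$ on $A$. Thus there is a region
that contains the first interval along $B$ and the second one along $A$. These intervals are
different because $\Gamma$ meets $\hat c_1$. Lemma \ref{lem:real} provides a Legendrian arc
$s$ from $B$ to $A$ in this region.

Let $F'$ be the part of $F$ between $\hat c_0$ and $s$. Prolong it backward along the cylinder
over $c_0$, so that it starts with a translate of $\hat c_0$ near the right end of $Q'$. This
translate and the side of $F'$ on $A$ have $\omega_{F'}=1$, while $s$ and the side on $B$ have
$\omega_{F'}=0$.

Shift $z$ so that $B$ has height $0$ at the right end of $Q'$, and let $h$ be the height of
$A$ there. By the Legendrian neighborhood theorem, the contact coordinates of $Q'$ extend to a
thin neighborhood of $s$ and of the side of $F'$ on $B$, in such a way that $B$ is the
$x$--axis, $s=\{\,x=x_1,\ 0\le y\le1,\ z=0\,\}$, and near the end of $s$ the front of $A$ is
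$z=x-x_1$. Here we used that $\omega_{F'}$ vanishes on both arcs. This guarantees that $s$
leaves $B$ on the side $y>0$, as $c_0$ does, that $A$ is oriented by increasing $x$, and that
after an isotopy $F'$ is transverse to $\partial_z$ along these two arcs.

Let $\eta$ be a small number of the same sign as $h$. Define a Legendrian arc $A'$ as follows.
It leaves $A$ in $Q'$ and goes to the height $\eta$ along the lift of a slightly compressed
copy of $c_0$. Then it follows the line $y=0$, $z=\eta$ until $x=x_1+\eta$, where it returns
to $A$ along a translate of $s$. For $\eta=0$, this path consists of three sides of $F'$.
Sliding $F'$ off $B$ in the $z$--direction, we obtain a disk that meets $L$ only in an arc of
$A$, and is bounded by that arc and $A'$. Both of them have $\omega=1$ relative to the disk.
By Lemma \ref{lem:replace}, replacing the arc of $A$ with $A'$ is a Legendrian isotopy.

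Since $y>0$ on $c_0$, the coordinates $x$ and $z$ increase together on its lift. So if $h>0$,
then $A'$ runs backward while it descends from the height $h$ to the height $\eta$. This is a
zigzag in $Q'$ whose front meets no other strand, which is impossible for a peak.

Therefore $h<0$. The front of the new strand is then a graph that runs just below $B$, and
crosses it once, at $x=x_1$. Slide this crossing back along $B$ until it is inside $Q'$. Now
the front in $Q'$ represents $a\sigma_i$. All changes took place in a neighborhood of $F'$,
away from the crossings of $a$. So the new crossing and the tangle outside of $Q'$ together
represent $\sigma_ib$, which means that this tangle is isotopic to $b$. After a smooth change
of coordinates outside of $I'\times\R^2$, the link is in position $(a\sigma_i,b)$ with the box
$Q'$.
\end{proof}

\subsection{The classification}

Let $U$ be the Legendrian unknot with $tb=-1$. Identify a neighborhood of it with a
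neighborhood of the zero section in $J^1(S^1)$, preserving the orientation of $U$ and the
coorientation of $\xi$. For a positive braid $a$, let $U(a)$ be the Legendrian satellite of
$U$ \cite{NT} whose pattern is a closed front, made of graphs, that represents $a$. This is
well defined up to Legendrian isotopy. Indeed, the oriented knot $U$ is unique \cite{EF}, and
two positive words for the same braid are related by the positive braid relations \cite{Ga},
which are Legendrian isotopies of fronts.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be a peak that is smoothly isotopic to the closure of $\beta$. We will show that it is
Legendrian isotopic to $U(\beta\Delta^2)$, with the components labeled as those of the closure
of $\beta$. As this also applies to $L_\beta$, the Theorem will follow.

Add a copy of $U$ to $L$ in a distant ball. The result $L^+$ is again a peak, and it is the
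closure of the braid $\beta^+$ obtained by adding a trivial strand to $\beta$. By Theorem
\ref{thm:bar}, Lemma \ref{lem:start}, and repeated use of Proposition \ref{prop:peel}, we can
bring $L^+$ into position $(\Delta\beta^+\Delta,1)$, where for the moment $\Delta$ has $q+1$
strands. We may choose the coordinates so that outside of $Q$ the strands stand still on the
$z$--axis.

Each of these outer strands can be closed up by a graph in $Q$ to an unknot with
$tb=-1-\omega/2$, where $\omega$ is taken relative to $\partial_z$. So they all have
$\omega\ge0$, and the one that belongs to $U$ has $\omega=0$. Because of the latter, we may
assume that $\xi=\ker(\di z-y\,\di x)$ holds not only in $Q$, but also near $U$.

Now take the other outer strands in the order of their distance from $U$. Replace each with a
parallel copy of the outer strand of $U$, at a small distance from it in the $z$--direction,
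and join the copy to the rest of the link by graphs near the two ends of $Q$. We keep the
order of the heights. Each replacement is across a disk in or near the plane $y=0$ that misses
the other strands. The new arc has $\omega=0$, so $tb$ does not decrease. By Lemma
\ref{lem:replace}, each replacement is a Legendrian isotopy.

At this point all of $L^+$ is given by a front that is a union of graphs. Contracting them
linearly toward the graph of $U$ moves $L^+$ into a standard neighborhood of $U$. If we delete
$U$ and read the front starting at $\beta$, we see that $L$ is a satellite of $U$ with the
pattern $\beta\Delta^2$.

It may happen that our coordinates reverse the coorientation of $\xi$. In that case we compose
them with $(y,z)\mapsto(-y,-z)$. This turns the pattern into
$\Delta^{-1}(\beta\Delta^2)\Delta=\Delta\beta\Delta$. That is a cyclic permutation of
$\beta\Delta^2$, so it is the same closed front with the same labels.
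\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A stabilization of $L_\beta$ is determined by the numbers of positive and negative zigzags on
each component. These can be recovered from $tb$ and $r$ of that component, which proves (a).
Every transverse link is the positive push-off of a Legendrian link, and negative zigzags do
not change the push-off (see \cite{EH1}). So only the numbers of positive zigzags matter, and
these are determined by the self-linking numbers $tb-r$. This proves (b). Finally, (c) holds
because $L_{\beta'}$ is a peak.
\end{proof}

\section{Examples}

For a braid-positive knot of genus $g$, we have $w-q=2g-1$. Thus it has exactly one Legendrian
representative for each pair $(tb,r)$ such that $tb+|r|\le2g-1$ and $tb+r$ is odd. It has
exactly one transverse representative for each odd self-linking number up to $2g-1$, and there
are no others. For a link, the same restrictions apply to each component, independently of the
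rest.

\begin{example}
The $(-2,3,7)$ pretzel knot is hyperbolic, so it cannot be reached from torus knots by cabling
or connected sums. It is the closure of $(\sigma_1\sigma_2)^5\sigma_1^2$, hence all of its
Legendrian representatives are stabilizations of a single one with $tb=9$ and $r=0$. In the
same way, Theorem \ref{thm:main} classifies the Legendrian and transverse representatives of
all Lorenz links \cite{BW}, of all links of plane curve singularities, and of all but one of
the L--space knots in the SnapPy census \cite{BK}.
\end{example}

\begin{example}
The self-linking number of a closed braid is its exponent sum minus its number of strands. By
the transverse Markov theorem \cite{OS}, two closed braids are transversely isotopic if and
only if they are related by conjugations and positive Markov moves (and their inverses). So
Corollary \ref{cor:main}(b) has a consequence that does not mention contact structures. Two
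braids, positive or not, that close up to the same braid-positive knot are related by these
moves exactly when their exponent sums differ by the same amount as their numbers of strands.
For braids of maximal self-linking number, this was shown in \cite{EVHM}.
\end{example}

\begin{remark}
Theorem \ref{thm:main} does not extend to either of the two most obvious larger classes of
links. Chekanov's knot $5_2$ is positive, yet it has two different representatives with
maximal $tb$ and $r=0$ \cite{Ch}. The cable of the trefoil found by Etnyre and Honda
\cite{EH3} is fibered and strongly quasipositive, yet it has peaks whose $tb$ is not maximal,
and it is not transversely simple.
\end{remark}

\end{document}
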